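# Subpolynomial Linear Sketches for the Earth Mover's Distance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Earth Mover's Distance on the planar grid $[\Delta]^2$, and on grids of any fixed dimension, can be approximated within $1\pm\varepsilon$ from
$$\exp\big(O((\log\Delta/\varepsilon)^{2/3}\log\log\Delta)\big)$$
oblivious linear measurements. For fixed $\varepsilon$ this is $\Delta^{o(1)}$. The best previous sketch, from 2009, needs polynomial size $\Delta^{\delta}$ for approximation $O(1/\delta)$. We also give a two-pass $O(\sqrt{\log\Delta}\,\log\log\Delta)$-approximation with polylogarithmically many measurements. The main ingredient is a primal–dual method that coordinates $K$ scales of a Lipschitz potential in about $\sqrt K$ rounds.

## 1. Introduction

Which norms can be estimated from few linear measurements? Andoni, Nguyễn, Polyanskiy and Wu [ANPW13] proved the tight bound $\Omega(n^{1-2/p}\log n)$ for $\ell_p^n$ with $p>2$. Their bound has since been transferred to all turnstile streaming algorithms [JLY26]. The answer is also known, up to logarithmic factors, for symmetric norms [BBCKY17] and Schatten norms [Yan26].

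For the planar Earth Mover's Distance (EMD), it has remained unknown whether a constant-factor approximation needs polynomially many measurements. We show that it does not, even for the factor $1+\varepsilon$.

Fix a dimension $k$ and a norm $|\cdot|$ on $\mathbb R^k$. All implied constants may depend on these two choices. Write $[\Delta]=\{0,\dots,\Delta-1\}$. For $x\in\mathbb R^{[\Delta]^k}$ with $\sum_p x_p=0$, define
$$\|x\|_{\rm EMD}=\min_\pi\sum_{p,p'}\pi(p,p')\,|p-p'|=\max\{\langle x,f\rangle: f:\mathbb R^k\to\mathbb R\text{ is 1-Lipschitz}\}.$$
Here $\pi\ge0$ has marginals $x^+$ and $x^-$, and the equality is Kantorovich–Rubinstein duality. If $x$ is the difference of two multisets of equal size, this is the cost of their cheapest perfect matching.

### Previous results

- Planar EMD embeds into $\ell_1$ with distortion $O(\log\Delta)$ [Cha02, IT03]. This gives an $O(\log\Delta)$-approximation in polylogarithmic space [Ind04]. Indyk posed the sketching complexity of EMD as an open problem in 2006; see [AKR15].
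- The best known trade-off is due to Andoni, Do Ba, Indyk and Woodruff [ADIW09]. It gives approximation $O(1/\delta)$ in space $\Delta^{\delta}$, up to logarithmic factors. Better bounds are known in special cases, for example when one multiset has few distinct points [YO14].
- Embeddings into $\ell_1$ cannot do better. The distortion is $\Omega(\sqrt{\log\Delta})$ by [NS07], and in fact $\Omega(\log\Delta)$ by [GO26].
- No sketch has both constant size and constant approximation [AKR15].

### New results

**Theorem 1.** For $\Delta\ge4$ and $0<\varepsilon<1/2$ there are a random matrix $A\in\mathbb R^{s\times[\Delta]^k}$ with
$$s\le \exp\Big(O\big((\log\Delta/\varepsilon)^{2/3}\log\log\Delta\big)\Big)$$
and a decoder with the following property. For every $x$ with $\sum_p x_p=0$, given $Ax$ and the randomness defining $A$, the decoder outputs $(1\pm\varepsilon)\|x\|_{\rm EMD}$ with probability at least $0.9$.

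For integer vectors with entries bounded by $U\ge 2$, the sketch can be stored in $s^{O(1)}\log U$ bits (Section 5). It therefore gives a one-pass turnstile streaming algorithm, and a simultaneous-message protocol, of that size.

**Theorem 2.** For every integer $1\le D\le\log\Delta$, the norm $\|x\|_{\rm EMD}$ can be approximated within a factor
$$1+O\big(\sqrt{\log\Delta}\,\log\log\Delta\,/D\big),$$
with probability at least $0.9$, from $(\log\Delta)^{O(D)}$ linear measurements made in $D+1$ adaptive passes.

Whether polylogarithmic size suffices for a constant approximation remains open.

### Idea of the proof

Write the Lipschitz potential $f$ as a sum of pieces, one for each cube of a randomly shifted quadtree. Group the levels into $K$ layers. If each layer is optimized separately, $K$ slopes add up and a factor $K$ is lost. This corresponds to the trade-off of [ADIW09].

To avoid the loss, the layers must coordinate. Each round of coordination multiplies our sketch size by roughly $\Delta^{O(1/K)}$, so we need $o(K)$ rounds. Generic methods for boosting a $K$-approximation, such as [She17], use at least about $K$ rounds and give nothing here.

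In our method, each block of the quadtree keeps its own guess of the slope it inherits from above. The guesses need not be right. Only the *signed sum* of their errors along a path affects the Lipschitz constant. A top-down sweep keeps this sum, accumulated over all rounds, at $\tilde O(\sqrt K)$, except on regions that can be discarded. Averaging $\tilde O(\sqrt K/\varepsilon)$ rounds then gives a nearly 1-Lipschitz potential. Its value can be estimated by nested sampling, and one linear sketch supplies all the samples.

We use several known ideas:

- shifted quadtrees and their decomposition into blocks [IT03, Ind07, ADIW09], and Lipschitz truncation [AF84];
- virtual queues [Nee10] and proximal primal–dual steps [CP11];
- local simulation of iterative algorithms [PR07], used for multistage stochastic programs in [ZJ25];
- precision sampling [AKO11], in its exponential [And17] and nested [CJLW22] forms.

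## 2. Multiscale potentials

We may assume that $\Delta=2^L$ with $L$ larger than a constant. In Sections 2 and 3 we assume $L^{-1/2}\le\varepsilon\le\varepsilon_0$ for a small constant $\varepsilon_0$. Powers of $1/\varepsilon$ are thus absorbed in $L^{O(1)}$.

Fix $x\ne0$ and put $\mathrm{OPT}=\|x\|_{\rm EMD}$. (On $x=0$ our decoders output $0$.) Distinct grid points are at distance $\Omega(1)$, so $\|x\|_1=O(\mathrm{OPT})$.

**Cubes.** Choose $\xi\in[\Delta]^k$ uniformly. The root cube is $[0,2\Delta]^k-\xi-(\frac12,\dots,\frac12)$. Subdivide it dyadically. Cubes of level $j=0,\dots,L+1$ have side $\Delta_j=2\Delta/2^j$, and those of level $L+1$ are the leaves. No grid point lies on the boundary of a cube.

Let $M=\lceil C_0L/\varepsilon^2\rceil$ for a large constant $C_0$. Divide each cube $Q$ into $M^k$ equal *mesh cells*. Let $V_Q$ be the space of continuous functions on $Q$ that are multilinear (affine in each coordinate) on every mesh cell. Such a function equals $\sum_z f(z)\chi_{Q,z}$, where $z$ ranges over the mesh vertices and the $\chi_{Q,z}$ are the usual hat functions. If $S\subseteq Q$, then functions in $V_Q$ restrict to functions in $V_S$.

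Put $\rho_0=C_0\Delta_0$ and $\rho_j=\varepsilon\Delta_j/L$ for $j\ge1$. Write $\rho_Q=\rho_j$ if $Q$ has level $j$. A family $c=(c_Q)$ is *admissible* if $c_Q\in V_Q$ and $\|c_Q\|_\infty\le\rho_Q$ for all $Q$. Define
$$\operatorname{val}(c)=\sum_Q\sum_{p\in Q}x_p\,c_Q(p),\qquad F_S^c=\sum_{Q\supseteq S}c_Q\big|_S .$$

**Atoms.** An *atom* is a pair $\alpha=(R,z)$, where $R$ is a cube and $z$ is one of its mesh vertices. It *lies in* $Q$ if $R\subseteq Q$. Set
$$y_\alpha=\rho_R\sum_{p\in R}x_p\,\chi_{R,z}(p),\qquad w(Q)=\sum_{\alpha\text{ in }Q}|y_\alpha|,\qquad W=\|y\|_1 .$$
The vector $y$ is linear in $x$, and
$$\operatorname{val}(c)=\sum_{\alpha=(R,z)}y_\alpha\,c_R(z)/\rho_R. \tag{1}$$
In particular, $W$ is the maximum of $\operatorname{val}(c)$ over admissible $c$.

**Lemma 3.** There are 1-Lipschitz functions $f_0,\dots,f_{L+1}$ on the root cube with the following properties, where $f_{-1}=0$.

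1. $f_j|_Q\in V_Q$ for every cube $Q$ of level $j$.
2. The family $c^*_Q=(f_j-f_{j-1})|_Q$, where $j$ is the level of $Q$, is admissible.
3. $\operatorname{val}(c^*)\ge(1-O(\varepsilon))\mathrm{OPT}$.

*Proof.* Let $f$ be an optimal potential with $f(0)=0$. Convolve it with a smooth probability density at scale $r=\Delta_j/(\varepsilon M)$. The result $g$ is 1-Lipschitz, is within $O(r)$ of $f$, and has second derivatives $O(1/r)$.

Interpolate $g$ multilinearly on the level-$j$ mesh, whose spacing is $\varepsilon r$. In a mesh cell, each partial derivative of the interpolant is a convex combination of difference quotients of $g$ along edges of that cell. It is therefore within $O(\varepsilon)$ of the corresponding derivative of $g$. So the interpolant is $(1+C_1\varepsilon)$-Lipschitz for a constant $C_1$, and it is within $O(r)$ of $f$.

Let $f_j$ be the interpolant divided by $1+C_1\varepsilon$. For $C_0$ large,
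$$\big\|f_j-f/(1+C_1\varepsilon)\big\|_\infty\le \varepsilon\Delta_j/(3L).$$
This gives $\|f_0\|_\infty\le\rho_0$ and, since $\Delta_{j-1}=2\Delta_j$, also $\|f_j-f_{j-1}\|_\infty\le\rho_j$. Finally,
$$\operatorname{val}(c^*)=\langle x,f_{L+1}\rangle\ge \mathrm{OPT}/(1+C_1\varepsilon)-\varepsilon\|x\|_1. \qquad\square$$

**Lemma 4.** With probability at least $0.99$ over $\xi$, the following holds for all admissible $c$ and all $\beta\ge0$. If $F_S^c$ is $\beta$-Lipschitz on $S$ for every leaf $S$, then
$$\operatorname{val}(c)\le(\beta+O(\varepsilon))\mathrm{OPT}.$$

*Proof.* Let $F$ equal $F_S^c$ in the interior of each leaf $S$. For an optimal plan $\pi$,
$$\operatorname{val}(c)=\sum_{p,p'}\pi(p,p')\,(F(p)-F(p')).$$
Let $n_j(p,p')$ be the number of level-$j$ boundary hyperplanes separating $p$ from $p'$. Along the segment from $p$ to $p'$, the level-$j$ term of $F$ jumps only at these hyperplanes, and by at most $2\rho_j$ each time. Hence
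$$F(p)-F(p')\le\beta|p-p'|+\sum_{j\ge1}2\rho_j\,n_j(p,p').$$
For $j\ge1$ we have $\mathbb E\,n_j(p,p')=\|p-p'\|_1/\Delta_j$. So the last sum has expectation $O(\varepsilon)|p-p'|$, and it does not depend on $c$. Sum against $\pi$ and apply Markov's inequality. $\square$

From now on, fix a shift for which Lemma 4 holds. Each piece of an admissible family is $O(M)$-Lipschitz. Lemmas 3 and 4 therefore give
$$\mathrm{OPT}/2\le W\le\Lambda\cdot\mathrm{OPT},\qquad \Lambda=O(LM)=L^{O(1)}, \tag{2}$$
where $\Lambda\ge 1$ does not depend on $x$.

**Tests.** Fix an $\varepsilon$-net of size $\varepsilon^{-O(1)}$ in the unit sphere of $|\cdot|$. A *test* $t$ consists of a cube $S_t$, a mesh cell of $S_t$, a corner of that cell, and a direction from the net. Each cube has $T=L^{O(1)}$ tests.

For $f\in V_Q$ with $Q\supseteq S_t$, the restriction of $f$ to the cell is a polynomial. Let $\partial_tf$ be its derivative at that corner in that direction. We use two facts.

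- If $f$ is 1-Lipschitz, then $|\partial_tf|\le1$.
- If $f\in V_S$ has $\partial_tf\le\beta$ for all tests at $S$, then $f$ is $\beta/(1-\varepsilon)$-Lipschitz on $S$. Indeed, the net bounds the dual norm of each corner gradient, and every gradient in a cell is a convex combination of its corner gradients.

Given admissible $c$ and a threshold $\beta\ge1$, call a cube $S$ *bad* if $\partial_tF_S^c>\beta$ for some test $t$ at $S$. The *pruned* family $c^\circ$ is obtained by setting $c_R=0$ whenever $R$ is contained in a bad cube.

**Lemma 5.** $\displaystyle \operatorname{val}(c)-\sum_{S\text{ bad}}w(S)\le\operatorname{val}(c^\circ)\le(1+O(\varepsilon))\,\beta\,\mathrm{OPT}.$

*Proof.* The first inequality follows from (1). On each leaf $S$, the function $F_S^{c^\circ}$ is either zero or the restriction of $F_R^c$ for a cube $R$ that is not bad. It is thus $\beta/(1-\varepsilon)$-Lipschitz, and Lemma 4 applies. $\square$

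## 3. Coordinating $K$ layers in about $\sqrt K$ rounds

This section describes a process on the whole tree of cubes. The decoder will evaluate only a small part of it.

### 3.1 Blocks and links

Fix integers $1\le b\le L$ and $1\le D\le L^2$, and put $K=\lceil(L+2)/b\rceil$. A cube of level $j$ belongs to *layer* $\lfloor j/b\rfloor\in\{0,\dots,K-1\}$. It is a *head* if $b$ divides $j$. The *block* $B(Q)$ of a head $Q$ consists of the cubes $R\subseteq Q$ in the same layer as $Q$.

A *decision* at a head $Q$ is a tuple $u=(\psi,(c_R)_{R\in B(Q)})$ such that:

- $\psi\in V_Q$ is 1-Lipschitz and vanishes at the lowest corner of $Q$, with $\psi=0$ if $Q$ is the root;
- $c_R\in V_R$ and $\|c_R\|_\infty\le\rho_R$ for each $R\in B(Q)$;
- $\varphi_R:=\psi+\sum_{R\subseteq R'\subseteq Q}c_{R'}$ is 1-Lipschitz on $R$ for each $R\in B(Q)$.

The function $\psi$ is the block's guess of the potential built above it. The decisions form a compact convex set $\mathcal U_Q$ that contains $0$ and does not depend on $x$. Decisions at all heads determine an admissible family $c$.

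A *link* is a pair $e=(t,i)$, where $t$ is a test and $1\le i\le\operatorname{layer}(S_t)$. Its weight is $w_e=w(S_t)$. Let $Q$ be the layer-$i$ head containing $S_t$, let $P$ be the parent cube of $Q$, and let $Q^-$ be the head with $P\in B(Q^-)$. The link has two *ends*, each a linear functional $g$ of a single decision:
$$g=\partial_t\varphi_P\ \text{ at }Q^-,\qquad g=-\partial_t\psi\ \text{ at }Q .$$
Both take values in $[-1,1]$. Their sum $r_e\in[-2,2]$ is the *mismatch* of the link.

Each block on the path to $S_t$ contributes a difference $\varphi-\psi$ to $F^c_{S_t}$. Regrouping these terms gives
$$\partial_tF^c_{S_t}=\partial_t\varphi_{S_t}+\sum_i r_{(t,i)}\le1+\sum_i r_{(t,i)}. \tag{3}$$

Lemma 3 supplies decisions $u_Q^*$. Use the pieces $c_R^*$, and at a head of level $j$ let $\psi$ be $f_{j-1}|_Q$ minus a constant. For these decisions **every mismatch is zero**.

### 3.2 Counters

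Let $J$ be the least positive integer with $72KT(L+2)\Lambda\,2^{-J}\le\varepsilon$. Then $J=O(\log L)$. Put
$$h=6\sqrt K,\qquad \eta=2^{-J}D,\qquad \beta=1+\frac{2J(h+2)}{D}. \tag{4}$$

A *counter* has a state $(q,\nu)$, initially $(0,\eta)$. It is *saturated* if $\nu=D$, and a saturated counter ignores its inputs. Otherwise, on input $r\in[-2,2]$, it does the following.

1. Set $q\leftarrow\max(q+r,0)$.
2. If now $q\ge h$, set $q\leftarrow0$ and $\nu\leftarrow2\nu$.

**Lemma 6.** Let a counter receive finitely many inputs $r_1,r_2,\dots$. Let $(q_a,\nu_a)$ be its state just before $r_a$, and let $\nu_{\rm fin}$ be the final value of $\nu$. Then
$$\sum_a\nu_a(2q_ar_a+r_a^2)\ge h^2(\nu_{\rm fin}-\eta).$$
If the counter never saturates, then $\sum_ar_a\le J(h+2)$.

*Proof.* Split the inputs into phases on which $\nu_a$ is constant. Step 1 increases $q^2$ by at most $2qr+r^2$. So a phase that ends in a doubling contributes at least $h^2\nu$ to the sum. The values of $\nu$ in these phases add up to $\nu_{\rm fin}-\eta$. An unfinished last phase contributes at least $0$. So does a saturated phase, in which $q=0$.

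Without saturation there are at most $J$ phases. In each, the sum of the inputs is at most the last value of $q$ before any reset, which is at most $h+2$. $\square$

Each test $t$ has two counters. One serves its links $(t,i)$ with $i$ even, and the other serves those with $i$ odd.

### 3.3 The process

Start with $u_Q^0=0$ at every head. In round $d=1,\dots,D$, process the layers $i=0,\dots,K-1$ in order:

1. Each head $Q$ of layer $i$ chooses a decision $u_Q^d$ by the rule below.
2. For every link $e=(t,i)$, the new mismatch $r_e^d$ is fed to its counter.

Let $(q_e^d,\nu_e^d)$ be the state of that counter just before it receives $r_e^d$. Because the two counters alternate, for $e=(t,i)$ this state is already fixed when layer $i-1$ begins. So **both ends of a link use the same state**, and that state does not depend on their decisions in the current round.

For an end $g$ of a link $e$, located at $Q$, define the convex quadratic
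$$P^d_{e,g}(u)=2\nu_e^d\Big[(q_e^d+r_e^{d-1})\,g(u)+\big(g(u)-g(u_Q^{d-1})\big)^2\Big].$$
Let $\operatorname{val}_Q(u)$ be the part of (1) with $R\in B(Q)$. Ideally, $Q$ would minimize
$$G_Q^d(u)=-\operatorname{val}_Q(u)+\sum_{(e,g)\text{ at }Q}w_e\,P^d_{e,g}(u).$$
Expanding $w_e$ as a sum over atoms gives $G_Q^d=\sum_{\alpha\text{ in }Q}|y_\alpha|\,H_{Q,\alpha}^d$, where for $\alpha=(R,z)$,
$$H_{Q,\alpha}^d(u)=-\mathbf 1_{R\in B(Q)}\operatorname{sgn}(y_\alpha)\frac{c_R(z)}{\rho_R}+\sum_{\substack{(e,g)\text{ at }Q\\ e=(t,i),\ S_t\supseteq R}}P^d_{e,g}(u). \tag{5}$$

**The rule.** If $w(Q)=0$, then $G_Q^d\equiv0$ and we set $u_Q^d=0$. Otherwise draw $m$ fresh independent atoms in $Q$, each with probability $|y_\alpha|/w(Q)$. Call these the *samples* $(Q,d,l)$, for $l=1,\dots,m$. Let $u_Q^d$ minimize the average of $H^d_{Q,\alpha}$ over the samples, subject to $u\in\mathcal U_Q$. Break ties lexicographically.

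**The output.** Let $c^d$ be the family chosen in round $d$, and let $\bar c=\frac1D\sum_dc^d$. Prune $\bar c$ with the threshold $\beta$ from (4). Draw $m$ more atoms at the root, called the samples of round $D+1$. Let $Y$ be the average of $\operatorname{sgn}(y_\alpha)\,\bar c_R^{\,\circ}(z)/\rho_R$ over these atoms $\alpha=(R,z)$.

### 3.4 Analysis

**Proposition 7.** For a suitable $m=2^{O(b)}L^{O(1)}$, independent of $x$, with probability at least $0.98$,
$$(1-O(\varepsilon))\,\mathrm{OPT}\le WY\le(1+O(\varepsilon))\,\beta\,\mathrm{OPT}.$$

*Proof.* **Sampling error.** Use the coordinates $c_R(z)/\rho_R$ and $\psi(z)/\operatorname{diam}(Q)$ on $\mathcal U_Q$. There are $2^{O(b)}L^{O(1)}$ of them, and all lie in $[-1,1]$. In these coordinates each end $g$ has coefficients $O(M)$. The sum in (5) has at most $2T(L+2)$ terms, and always $\nu\le D$ and $q\le h$. So $H^d_{Q,\alpha}$ is a quadratic polynomial with coefficients bounded by $L^{O(1)}$. For every $\alpha$, it is determined before the samples $(Q,d,\cdot)$ are drawn.

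Let $\widehat G_Q^d$ be $w(Q)$ times the sampled average, and put
$$\mathrm{err}_Q^d=\sup_{u,u'\in\mathcal U_Q}\big|\langle\nabla G_Q^d(u)-\nabla\widehat G_Q^d(u),\,u'-u\rangle\big|.$$
Bounding the standard deviation of each coefficient separately gives
$$\mathbb E\,\mathrm{err}_Q^d\le w(Q)\,2^{O(b)}L^{O(1)}/\sqrt m .$$
Choose $m\ge(\Lambda/\varepsilon)^2$ so that this is at most $\varepsilon w(Q)/(K\Lambda)$. The heads have total weight at most $KW$. Write $\mathrm{err}^d=\sum_Q\mathrm{err}_Q^d$. By (2) and Markov's inequality, with probability at least $0.99$,
$$\frac1D\sum_d\mathrm{err}^d\le100\,\varepsilon\,\mathrm{OPT}. \tag{6}$$

**One round.** Since $u_Q^d$ minimizes $\widehat G_Q^d$ on a convex set,
$$\langle\nabla G_Q^d(u_Q^d),\,u_Q^*-u_Q^d\rangle\ge-\mathrm{err}_Q^d.$$
Write $g^d$ and $g^*$ for the values of an end at $u^d$ and $u^*$. Sum over all heads and group the two ends of each link. Since $u^*$ has no mismatch,
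$$\operatorname{val}(c^d)-\operatorname{val}(c^*)+\mathrm{err}^d\ge\sum_e2w_e\nu_e^d\Big[(q_e^d+r_e^{d-1})r_e^d-\sum_{g\in e}2(g^d-g^{d-1})(g^*-g^d)\Big].$$
Let $\Phi_e^d=\sum_{g\in e}(g^*-g^d)^2$, which lies in $[0,8]$. Then
$$\sum_{g\in e}2(g^d-g^{d-1})(g^*-g^d)=\Phi_e^{d-1}-\Phi_e^d-\sum_{g\in e}(g^d-g^{d-1})^2.$$
Also,
$$2r_e^{d-1}r_e^d+2\sum_{g\in e}(g^d-g^{d-1})^2\ge2r_e^{d-1}r_e^d+(r_e^d-r_e^{d-1})^2\ge(r_e^d)^2 .$$
Combining the last three displays,
$$\operatorname{val}(c^d)-\operatorname{val}(c^*)+\mathrm{err}^d\ge\sum_ew_e\nu_e^d\Big[2q_e^dr_e^d+(r_e^d)^2-2(\Phi_e^{d-1}-\Phi_e^d)\Big]. \tag{7}$$

**All rounds.** The sequence $\nu_e^d$ is nondecreasing in $d$. Summation by parts gives
$$\sum_d\nu_e^d(\Phi_e^{d-1}-\Phi_e^d)\le 8\nu_e^1+8\sum_{d<D}(\nu_e^{d+1}-\nu_e^d)=8\nu_e^D .$$
Sum (7) over $d$ and group the links by counter. A counter of a test $t$ serves at most $K$ links, all of weight $w(S_t)$. By Lemma 6, it contributes at least
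$$w(S_t)\big[h^2(\nu_{\rm fin}-\eta)-16K\nu_{\rm fin}\big]=w(S_t)\big[20K\nu_{\rm fin}-36K\eta\big].$$

Call a test saturated if one of its counters is. Such a counter has $\nu_{\rm fin}=D$. Divide by $D$ and use (6):
$$\operatorname{val}(\bar c)-\operatorname{val}(c^*)+100\,\varepsilon\,\mathrm{OPT}\ \ge\sum_{t\text{ saturated}}w(S_t)-72K2^{-J}\sum_tw(S_t).$$
We have $\sum_tw(S_t)\le T(L+2)W$. By (2) and the choice of $J$, the subtracted term is at most $\varepsilon\,\mathrm{OPT}$. Lemma 3 now gives
$$\operatorname{val}(\bar c)-\sum_{t\text{ saturated}}w(S_t)\ge(1-O(\varepsilon))\,\mathrm{OPT}. \tag{8}$$

**Pruning.** If $t$ is not saturated, average (3) over the rounds and apply Lemma 6 to both counters:
$$\partial_tF^{\bar c}_{S_t}\le1+\frac1D\sum_{d,i}r^d_{(t,i)}\le1+\frac{2J(h+2)}D=\beta .$$
So every bad cube has a saturated test. By (8) and Lemma 5,
$$(1-O(\varepsilon))\,\mathrm{OPT}\le\operatorname{val}(\bar c^{\,\circ})\le(1+O(\varepsilon))\,\beta\,\mathrm{OPT}.$$

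By (1), $WY$ has conditional mean $\operatorname{val}(\bar c^{\,\circ})$. Its conditional standard deviation is at most $W/\sqrt m\le\varepsilon\,\mathrm{OPT}$. By Chebyshev's inequality it is within $10\,\varepsilon\,\mathrm{OPT}$ of that mean with probability at least $0.99$. $\square$

### 3.5 The output depends on few samples

Define the *requested* samples recursively.

- The $m$ samples of round $D+1$ are requested.
- If a requested sample of round $d$ returns the atom $\alpha$, it requests every sample $(Q,d',l)$ such that $\alpha$ lies in $Q$ and $d'<d$.

**Lemma 8.** At most $(Km+1)^{D+1}$ samples are requested. The value $Y$ can be computed from the atoms $\alpha$ that they return and the signs $\operatorname{sgn}(y_\alpha)$, with no other information about $x$.

*Proof.* An atom lies in at most $K$ heads. If $a_d$ is the largest possible size of the recursion started by a sample of round $d$, then $a_d\le1+Km\sum_{d'<d}a_{d'}$. Hence $a_d\le(Km+1)^{d-1}$, which gives the count.

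We prove the following claim by induction on $d$. If a requested sample of round $d$ returns $\alpha$, then we can compute $u_Q^{d'}$ for all $d'<d$ and all heads $Q$ containing $\alpha$.

Compute these decisions in order of $d'$, and from the top down within each round. For $u_Q^{d'}$ we need the polynomials $H^{d'}_{Q,\alpha'}$ for the atoms $\alpha'$ returned by the samples $(Q,d',\cdot)$. Those samples are requested. By (5), $H^{d'}_{Q,\alpha'}$ involves only tests at cubes containing $\alpha'$. It is therefore determined by $\alpha'$, its sign, and two kinds of decisions:

- decisions from rounds before $d'$ at heads containing $\alpha'$, which are known by the induction hypothesis;
- decisions from round $d'$ at heads strictly above $Q$, which have already been computed.

This proves the claim. Apply it with $d=D+1$. For each final atom $(R,z)$ we obtain $\bar c$ on every cube containing $R$. This determines whether $R$ is pruned, and hence determines $\bar c^{\,\circ}_R(z)$. $\square$

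## 4. Drawing the samples from one linear sketch

### 4.1 Estimating many norms

We use Indyk's $\ell_1$ sketch [Ind06]. Take $O(\tau^{-2})$ inner products of a vector $X$ with independent vectors of i.i.d. standard Cauchy entries. The median of their absolute values is $(1\pm\tau)\|X\|_1$ with probability at least $0.99$. The next lemma combines this with hashing, as in [CM05].

**Lemma 9.** Let $X_1,\dots,X_N$ be vectors of known dimensions, and let $Z=\sum_v\|X_v\|_1$. There is an oblivious linear sketch with $O(\tau^{-3}\log(N/\theta))$ rows from which, with probability at least $1-\theta$, we obtain:

- every $\|X_v\|_1$ to within $\tau Z$;
- every one-dimensional $X_v$ itself to within $\tau Z$.

This remains true if each measurement is perturbed by at most $\tau Z/2$.

*Proof.* Hash the indices into $\lceil100/\tau\rceil$ buckets. For each bucket, store an $\ell_1$ sketch of accuracy $\tau/10$ of the concatenation of its vectors. Also store the sum of its one-dimensional vectors.

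With probability at least $0.9$, the other vectors in the bucket of $v$ have total norm at most $\tau Z/10$. So each desired estimate has error at most $\tau Z/5$ with probability at least $0.8$. Take medians over $O(\log(N/\theta))$ repetitions. All estimates are 1-Lipschitz functions of the measurements in the maximum norm, which gives the last claim. $\square$

### 4.2 Nested sampling

Put $n_0=K(D+1)m$ and $n=((K+1)n_0)^{D+1}$. By Lemma 8, at most $n$ samples are requested.

**Proposition 10.** The samples of Section 3 can be generated jointly with an oblivious linear sketch of $x$ that has $n^{O(1)}L^{O(K)}$ rows, so that the following holds with probability at least $0.95$. From the sketch and its randomness, one recovers all requested samples, their signs, and an estimate $\widehat W=(1\pm\varepsilon)W$.

*Proof.* **The sampling tree.** Form a tree whose internal nodes are the heads and whose leaves are the atoms. The children of a head $Q$ are the heads of the next layer inside $Q$, together with the atoms $(R,z)$ with $R\in B(Q)$. Put $w(\alpha)=|y_\alpha|$. Then the weight of each head is the sum of the weights of its children. The tree has depth at most $K$ and has $N=2^{O(L)}$ nodes.

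A *label* is a triple $\lambda=(i,d,l)$ consisting of a layer, a round in $\{1,\dots,D+1\}$, and an index $l\le m$. There are $n_0$ labels. Draw independent standard exponential variables $E_v^\lambda$ for all labels $\lambda$ and all non-root nodes $v$.

If $w(Q)>0$, the *race* $(\lambda,Q)$ gives each child $v$ of $Q$ the *score* $w(v)/E_v^\lambda$. The highest score wins. View the reciprocals of the scores as exponential arrival times. Then:

- (a) The child $v$ wins with probability $w(v)/w(Q)$.
- (b) The top score is $w(Q)/E$, where $E$ is a standard exponential variable.
- (c) The top two scores are within a factor $1+\gamma$ with probability at most $\gamma$.

For (c), condition on the winner and its arrival time $t_1$. The wait for the next arrival is exponential with rate at most $w(Q)$. It is at most $\gamma t_1$ with probability at most $\gamma t_1w(Q)$, and $\mathbb E\,t_1=1/w(Q)$.

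To generate the sample $(Q,d,l)$ at a head of layer $i$, start at $Q$ and follow the winners of the races with label $(i,d,l)$ down to an atom. By (a), this has the required distribution. Distinct samples depend on disjoint sets of exponential variables, so they are independent.

**The sketch.** Call a sequence of labels *legal* if it has at most $D+1$ constant runs. For each length $a\le K$ there are at most $n$ legal sequences. For a node $v$ with path $\mathrm{root}=v_0,v_1,\dots,v_a=v$, define
$$\mu(v)=\sum_{(\lambda_1,\dots,\lambda_a)\text{ legal}}\ \prod_{j=1}^a\frac1{E_{v_j}^{\lambda_j}},\qquad\mu(\mathrm{root})=1 .$$
These multipliers do not depend on $x$. Hence the vectors
$$X_v=\mu(v)\,(y_\alpha)_{\alpha\text{ a leaf of the subtree at }v}$$
are linear in $x$. They satisfy $\|X_v\|_1=\mu(v)w(v)$, so $Z=\sum_v\mu(v)w(v)\ge W$. Set
$$\Gamma=1+\ln(100Nn_0)=O(L),\qquad\gamma=\frac1{100Kn},\qquad\tau=\frac{\gamma}{400(K+1)\,n\,\Gamma^{2K}} .$$
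Our sketch is that of Lemma 9 for the vectors $X_v$, with this $\tau$ and with $\theta=0.01$. It has $n^{O(1)}L^{O(K)}$ rows.

**Good events.** With probability at least $0.95$, all of the following hold.

1. Every $E_v^\lambda$ is at least $1/(100Nn_0)$.
2. $Z\le100(K+1)\,n\,\Gamma^KW$.
3. Every race $(\lambda,Q)$ has top score at least $w(Q)/\Gamma$.
4. In every race used by a requested sample, the top two scores differ by more than a factor $1+\gamma$.
5. The sketch of Lemma 9 succeeds.

Events 1 and 3 each fail with probability at most $0.01$, by a union bound and (b).

For event 2, note that $\mathbb E\big[E^{-1}\mathbf 1_{E\ge1/(100Nn_0)}\big]\le\Gamma$. The factors of each product in $\mu(v)$ are independent, and the nodes at any one depth have total weight at most $W$. Hence $\mathbb E[Z\,\mathbf 1_{\text{event }1}]\le(K+1)n\Gamma^KW$. By Markov's inequality, event 2 costs a further $0.01$.

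For event 4, expose the races one at a time, as the recursion first needs them. The choice of the next race depends only on races already exposed, and distinct races use disjoint variables. At most $Kn$ races are exposed. By (c), the failure probability is at most $Kn\gamma=0.01$.

**Decoding.** Assume these events. We know every weight $w(v)$ to within $\tau Z/\mu(v)$. Event 2 gives
$$\tau Z\le\tfrac\gamma4\,\Gamma^{-K}W. \tag{9}$$

Consider a race $(\lambda,Q)$ used by a requested sample, and let $v_0,\dots,v_a=Q$ be the path to $Q$. There is a legal sequence $(\lambda_1,\dots,\lambda_a,\lambda)$ such that each $v_j$ won the race $(\lambda_j,v_{j-1})$. To see this, follow the chain of requests leading to the sample. Each request keeps a prefix of the previous labelled path and appends one run. Rounds strictly decrease along the chain, so there are at most $D+1$ runs.

Let $\kappa=\prod_{j\le a}1/E_{v_j}^{\lambda_j}$. Event 3 gives $w(v_j)/E_{v_j}^{\lambda_j}\ge w(v_{j-1})/\Gamma$ for each $j$. Multiplying these inequalities,
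$$\kappa\,w(Q)\ge\Gamma^{-a}W. \tag{10}$$
Every child $v$ of $Q$ has $\mu(v)\ge\kappa/E_v^\lambda$. By (9), (10) and $a\le K-1$, we therefore know its score to within
$$\frac{\tau Z}{\kappa}\le\frac\gamma4\cdot\frac{w(Q)}\Gamma\le\frac\gamma4\cdot(\text{top score}).$$
By event 4, the largest estimated score belongs to the true winner. By induction along the recursion, the decoder finds every requested atom.

The argument for (10) also gives $\mu(\alpha)|y_\alpha|\ge\Gamma^{-K}W>\tau Z$ for each requested atom. So the estimate of the scalar $X_\alpha$ has the correct sign. Finally, the estimate $\widehat W$ of the root's weight has error at most $\tau Z\le\gamma W\le\varepsilon W$. $\square$

## 5. Proofs of the theorems

### Proof of Theorem 1

It suffices to obtain error $O(\varepsilon)$ for $\varepsilon\le\varepsilon_0$, because rescaling $\varepsilon$ changes only the constant in the exponent.

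If $\varepsilon^{2/3}L^{1/3}<\log L$, then $(L/\varepsilon)^{2/3}\log L>L$, and the identity matrix meets the bound. Otherwise $\varepsilon\ge L^{-1/2}$, and we take
$$b=\lceil\varepsilon^{2/3}L^{1/3}\rceil\ge\log L,\qquad D=\lceil2J(h+2)/\varepsilon\rceil .$$
Then $K=O((L/\varepsilon)^{2/3})$, $D=O(\sqrt K\log L/\varepsilon)\le L^2$, and $\beta\le1+\varepsilon$.

Use the sketch of Proposition 10, compute $Y$ by Lemma 8, and output $\widehat WY$. By Lemma 4 and Propositions 7 and 10, the output is $(1\pm O(\varepsilon))\mathrm{OPT}$ with probability at least $1-0.01-0.02-0.05>0.9$.

Since $\log n_0=O(b+\log L)=O(b)$, the number $s$ of rows satisfies
$$\log s=O(Db+K\log L)=O\Big(\Big(\frac{b\sqrt K}\varepsilon+K\Big)\log L\Big)=O\big((L/\varepsilon)^{2/3}\log L\big).\qquad\square$$

### Bit complexity

Assume event 1. Outside a further event of probability $0.01$ for the Cauchy variables, all entries of $A$ are at most $2^{L^{O(1)}}$ in absolute value.

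Round the entries to multiples of $c\tau$, for a small constant $c$. Since $\|x\|_1=O(\mathrm{OPT})=O(W)=O(Z)$, each measurement changes by at most $\tau Z/2$, which Lemma 9 tolerates. For integer $x$ with $\|x\|_\infty\le U$, each measurement then takes $L^{O(1)}+O(\log U)$ bits.

The matrix is defined on all of $\mathbb R^{[\Delta]^k}$, so the sketch can be maintained under arbitrary insertions and deletions. Only the final vector must sum to zero.

This count treats the randomness as public. Newman's argument [New91] removes that assumption non-uniformly. By Chernoff and union bounds, there is a fixed list of $O(\Delta^k\log U)$ outcomes of the randomness such that, for every input, at least two thirds of them succeed. The algorithm stores a random index into this list.

### Proof of Theorem 2

Take $b=1$ and $\varepsilon=L^{-1/2}$. Then $K=L+2$ and $m=L^{O(1)}$. At most $n=L^{O(D)}$ samples are requested. Since $D\le L$, the approximation factor in Proposition 7 is
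$$(1+O(\varepsilon))\,\beta=1+O(\sqrt L\log L/D).$$

In the first pass, estimate $W$ within $1\pm\varepsilon$ by an $\ell_1$ sketch, and draw the samples of round $D+1$. In each later pass, draw the samples that have been requested but not yet drawn. Rounds strictly decrease along requests, so $D+1$ passes suffice.

It remains to draw one sample from a known head $Q$ in one pass. Run a single race among the atoms in $Q$, with fresh exponentials $E_\alpha$, and apply Lemma 9 to the scalars $X_\alpha=y_\alpha/E_\alpha$. Let $\theta=1/(500n)$ and $\Gamma'=1+\ln(N/\theta)$. The estimates used for events 1–4 show that, except with probability $4\theta$:

- $\sum_\alpha|X_\alpha|\le\Gamma'w(Q)/\theta$;
- the top score is at least $w(Q)/\Gamma'$;
- the top two scores differ by more than a factor $1+\theta$.

Lemma 9, with $\tau=\theta^2/(4\Gamma'^2)$ and failure probability $\theta$, then identifies the winner and its sign. This takes $L^{O(D)}$ measurements per sample, and hence $L^{O(D)}$ in total. All samples are correct except with probability $5\theta n=0.01$. Lemma 4, Proposition 7 and Lemma 8 complete the proof. $\square$
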